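\documentclass[10pt,a4paper]{amsart}
\usepackage[centering,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{df}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\wt}{\widetilde}

\title{CAT(0) metrics and the homotopy type at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an open contractible manifold of dimension at least $7$ carries a complete polyhedral CAT(0) metric if and only if it is pseudo-collarable, its Chapman--Siebenmann obstruction vanishes, and its end has the pro-homotopy type of a sequence of PL maps with acyclic fibres between polyhedral homology spheres. Hence the existence of such a metric depends only on the infinite simple homotopy type. We also give existence criteria which involve only the $4$-skeleta of cross-sections of the end, or only the fundamental group at infinity. The proofs rest on an s-cobordism theorem for non-PL triangulations, in which Whitney discs run through the singular set.
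\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}
Gromov \cite{Gr} asked whether open manifolds other than $\R^n$ can have globally nonpositive curvature in a synthetic sense. For CAT(0) metrics there are none in dimensions $n\leq 4$, the last case being due to Lytchak, Nagano and Stadler \cite{LNS}. For $n\geq 5$ the first examples were found by Davis and Januszkiewicz \cite{DJ}. Ancel and Guilbault \cite{AG2} added the interiors of compact contractible manifolds, and with Davis \cite{ADG} they treated manifolds built by reflections. The problem of finding necessary and sufficient conditions is posed in \cite{LNS}.

For polyhedral metrics, Adiprasito and Funar made two advances. In \cite{AF1} they found necessary conditions on the topology at infinity. In \cite{AF1,AF2}, building on \cite{AB}, they showed that a metric exists exactly when the manifold has a collapsible triangulation. They asked how to pass from conditions at infinity to such a triangulation. The usual tool for turning homotopy data into collapses is the PL s-cobordism theorem. It cannot work here, because a PL triangulation which collapses gives only $\R^n$. In this paper we prove an s-cobordism theorem which uses the singularities of a triangulation, and with it we reduce the existence of polyhedral CAT(0) metrics to homotopy theory.

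\subsection{CAT(0) metrics and collapsibility}
As in \cite{AF2}, a \emph{polyhedral} metric is a complete length metric on a locally finite complex whose cells are convex polytopes of constant curvature, of finitely many isometry types. Triangulations of manifolds are not assumed to be PL. A locally finite complex is \emph{arborescent} if it is an increasing union of finite subcomplexes, starting from a vertex, each of which collapses onto the previous one.

\begin{prop}[\cite{AF1,AF2}]\label{AF}
A complex with a polyhedral CAT(0) metric has an arborescent subdivision. Conversely, a finite dimensional arborescent complex is PL homeomorphic to a CAT(0) cube complex.
\end{prop}

\subsection{Pseudo-collars}
An open manifold $M$ is \emph{pseudo-collarable} \cite{Gu} if it is exhausted by compact submanifolds $M_j$ for which $\partial M_j\subset M-\inte M_j$ is a homotopy equivalence. The torsions of the cobordisms $M_{j+1}-\inte M_j$ then define the Chapman--Siebenmann obstruction $\tau_\infty(M)\in\lim^1 \mathrm{Wh}(\pi_1\partial M_j)$; see \cite{ChS}.

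A compact cobordism $(W;N,N')$ of closed topological manifolds is a \emph{plus cobordism} if $N\subset W$ is a simple homotopy equivalence. It determines a homotopy class $\rho\colon N'\to N$. By \cite[\S5]{AF1}, an open contractible manifold of dimension at least $6$ is pseudo-collarable with $\tau_\infty=0$ if and only if it can be written as
\begin{equation}\label{dec}
M=M_0\cup W_1\cup W_2\cup\cdots ,
\end{equation}
where $M_0$ is compact and contractible with boundary $N_0$, and the $(W_j;N_{j-1},N_j)$ are plus cobordisms. By \cite[Theorem 1]{AF1}, this holds whenever $M$ has a polyhedral CAT(0) metric. The $N_j$ are homology spheres, so they have PL structures \cite{KS}.

\subsection{Ends of PL acyclic type}
Homology manifolds will always be polyhedra, and homology has integer coefficients unless stated otherwise. A map of compact polyhedra is \emph{PL acyclic} if it is PL and every point inverse has the homology of a point.

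\begin{df}
The end of an open $n$-manifold is \emph{of PL acyclic type} if its system of neighbourhoods of infinity is isomorphic, in the pro-homotopy category, to a sequence
\[ S_0\xleftarrow{\ c_1\ }S_1\xleftarrow{\ c_2\ }S_2\longleftarrow\cdots \]
of closed homology $(n-1)$-manifolds and PL acyclic maps.
\end{df}

This is an invariant of the proper homotopy type. The $S_j$ need not embed in the manifold, and no condition is imposed on torsion.

\subsection{The main results}

\begin{thm}\label{main}
For an open contractible manifold $M$ of dimension $n\geq 7$ the following are equivalent:
\begin{enumerate}
\item $M$ carries a polyhedral CAT(0) metric;
\item $M$ is homeomorphic to a CAT(0) cube complex;
\item $M$ is pseudo-collarable, $\tau_\infty(M)=0$, and the end of $M$ is of PL acyclic type.
\end{enumerate}
\end{thm}

Let $\sigma_\infty$ denote the finiteness obstruction at infinity \cite{ChS}.

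\begin{cor}\label{inv}
Let $M$ be an open $n$-manifold, $n\geq 7$, which is properly homotopy equivalent to a polyhedral CAT(0) $n$-manifold. Then $M$ carries a polyhedral CAT(0) metric if and only if $\sigma_\infty(M)=0$ and $\tau_\infty(M)=0$. In particular, the existence of such a metric is an invariant of infinite simple homotopy type.
\end{cor}

This cannot be deduced from a rigidity theorem: one proper homotopy type can contain infinitely many open contractible manifolds, even with $\sigma_\infty=\tau_\infty=0$ \cite{Ki}.

The next result constructs the metric from low dimensional data, with no PL map given in advance. We call a normal subgroup \emph{strongly perfect} if it is the normal closure of a finitely generated perfect subgroup.

\begin{thm}\label{four}
Let $M$ be as in \eqref{dec}, of dimension $n\geq 7$. Suppose that each kernel $P_j=\ker(\pi_1N_j\to\pi_1N_{j-1})$ is strongly perfect, and that for each $j$ one of the following holds:
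\begin{enumerate}
\item[(a)] $\rho_j\colon N_j\to N_{j-1}$ has a homotopy section over the $4$-skeleton of $N_{j-1}$;
\item[(b)] $\pi_1N_j\to\pi_1N_{j-1}$ splits and $H_2(P_j)=H_3(P_j)=H_4(P_j)=0$.
\end{enumerate}
Then $M$ is homeomorphic to a CAT(0) cube complex.
\end{thm}

\begin{cor}\label{groups}
Let $M$ be an open contractible manifold of dimension $n\geq 7$. Suppose that its fundamental group at infinity is represented by split epimorphisms of finitely presented groups, with strongly perfect kernels satisfying $H_2=H_3=H_4=0$. Then $M$ carries a polyhedral CAT(0) metric if and only if it is pseudo-collarable and $\tau_\infty(M)=0$.
\end{cor}

For example, this applies to the sequence $A_1\leftarrow A_1*A_2\leftarrow\cdots$ for any finitely presented acyclic groups $A_i$. Thus for such groups the necessary conditions of \cite{AF1} are sufficient.

Both theorems rest on the following one. A \emph{triangulated homology sphere} is a polyhedron which is a closed topological manifold with the homology of a sphere. The \emph{regular part} $S^{\reg}$ of a polyhedron $S$ is the set of points near which it is a PL manifold.

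\begin{thm}\label{scob}
Let $c\colon\wt S\to S$ be a PL acyclic map of triangulated homology $m$-spheres, $m\geq 6$. There is a triangulated manifold $Y_c$ with boundary $S\sqcup\wt S$, which collapses onto $S$, induces the homotopy class of $c$, and has the following property. Let $Y$ be obtained from $Y_c$ by attaching PL handles of indices between $2$ and $m-2$ to $\wt S^{\reg}$. If $S\subset Y$ is a simple homotopy equivalence, then $Y$ collapses onto $S$.
\end{thm}

The handles need not cancel over the group ring of $\pi_1\wt S^{\reg}$, and they may change the homotopy type of the upper boundary. They cancel only over the smaller ring $\Z[\pi_1S]$. The missing Whitney discs are supplied by a singular set of codimension four.

\subsection{Comments and questions}
Question 2 of \cite{AF1} asks whether certain infinite mapping cylinders of acyclic maps, of the kind constructed by Daverman and Tinsley \cite{DT}, have collapsible triangulations. For $n\geq7$, Theorem \ref{main} shows that the answer depends only on the pro-homotopy type of the sequence of maps. The singular pieces that we use are higher dimensional versions of the arc spines of \cite{AG1}. We also rely on the homology surgery of Cappell and Shaneson \cite{CaS}, and on the work of Hausmann and Vogel \cite{Ha,HV,Vo} on the plus construction.

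Our results have three limits. We do not treat $n=5,6$. The necessity of condition (3) is proved only for polyhedral metrics. Finally, we do not reduce that condition to algebra in general. For a single plus cobordism with a prescribed PL structure on its base, a section over the $2$-skeleton is necessary for a collapse, and one over the $4$-skeleton is sufficient if the kernel is strongly perfect (Proposition \ref{section}).

\begin{ques}
Is a section over the $2$-skeleton sufficient?
\end{ques}

Our method would need a four dimensional version of Proposition \ref{HV}.

\section{Preliminaries}\label{prelim}

From now on $m=n-1\geq 6$. We write $CL$ for the cone on $L$, and refer to \cite{RS} for PL topology.

\subsection{Homology manifolds}
A homology manifold of dimension at most $3$ is a PL manifold. It follows that the singular set of any homology manifold has codimension at least $4$. Removing it does not change $H_0$ or $H_1$, and the inclusion of the regular part is onto on $\pi_1$. A homology manifold without boundary, of dimension at least $5$, is a topological manifold if and only if its vertex links are simply connected (Cannon and Edwards; see \cite{Ca,GS}).

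Every finitely generated perfect group is a quotient of the fundamental group of a finite acyclic $2$-complex: take as relators expressions of the generators as products of commutators. Maps of $2$-complexes into PL manifolds of dimension at least $5$ will be made embeddings by general position.

\subsection{Acyclic maps and collapses}
By the Vietoris--Begle theorem, a PL acyclic map is a homology equivalence with any local coefficients, and compositions of PL acyclic maps are PL acyclic.

\begin{lem}\label{crush}
Let $B$ be a compact acyclic homology manifold. Every PL acyclic map $c\colon\partial B\to L$ extends to a PL acyclic map $B\to CL$ under which the preimage of $L$ is $\partial B$.
\end{lem}
\begin{proof}
Triangulate so that $c$ is simplicial and $\partial B$ is full, and send all other vertices to the apex. The preimage of the apex is the complementary full subcomplex $B_0$, a deformation retract of $\inte B$. The preimage of an interior point of the segment from $x\in L$ to the apex projects onto $c^{-1}(x)$. Over an interior point of a simplex $\tau$, the fibre of this projection is $\lk(\tau)\cap B_0$. This is a deformation retract of the interior of the acyclic homology manifold $\lk(\tau)$. So all point inverses are acyclic.
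\end{proof}

\begin{lem}\label{cyl}
Let $S$ and $S'$ be closed homology $m$-manifolds.
\begin{enumerate}
\item The simplicial mapping cylinder of a PL acyclic map $c\colon S'\to S$ is a homology manifold with boundary $S\sqcup S'$, and it collapses onto $S$.
\item Let $Y$ be a compact homology manifold with boundary $S\sqcup S'$ which collapses onto $S$. Then the induced homotopy class $S'\to S$ contains a PL acyclic map $c$.
\item In {\rm(2)}, let $U\subset S^{\reg}$ be a regular neighbourhood of a $2$-complex. We can choose $c$ and an embedding $U\subset S'$ so that $c$ is the identity on $U$ and maps $S'-\inte U$ to $S-\inte U$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The simplicial cylinder collapses onto $S$ and is homeomorphic to the topological one \cite{Co}. The latter is a homology manifold away from $S$. A small deleted neighbourhood of $x\in S$ has the homology of $c^{-1}(x)$, so $x$ is a boundary point.

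(2) By \cite[\S8]{Co}, a collapse gives a PL retraction $p\colon Y\to S$ such that each $p^{-1}(x)$ collapses to $x$. Moreover, $p^{-1}(A)$ then collapses onto $A\cup p^{-1}(B)$ for all subpolyhedra $B\subset A\subset S$. Put $c=p|S'$, and let $O$ be a small open cone neighbourhood of $x$. Duality gives
\[ H_i(p^{-1}O,\,c^{-1}O)\cong H_c^{m+1-i}(p^{-1}O,\,O)=0 .\]
So $c^{-1}(x)\simeq c^{-1}(O)$ is acyclic.

(3) The singular set of $Y$, and hence its image under $p$, has dimension at most $m-3$. After an ambient isotopy of $S$ we may assume that $U$ misses this image, and that it is a derived neighbourhood in a triangulation for which $p$ is simplicial. Then $p^{-1}(\partial U)$ and $p^{-1}(U)$ are PL manifolds. They collapse onto the parts $\partial U$ and $U\cup p^{-1}(\partial U)$ of their boundaries. By the regular neighbourhood theorem,
\[(p^{-1}U,\,p^{-1}\partial U)\cong(U,\partial U)\times I.\]
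Now collapse $p^{-1}(S-\inte U)$ onto $(S-\inte U)\cup(\partial U\times I)$, and then project $U\times I$ to $U$. This gives a new retraction with contractible point inverses, to which the argument of (2) applies.
\end{proof}

\begin{lem}\label{kernel}
Let $c\colon S'\to S$ be a PL acyclic map of closed connected homology $m$-manifolds. There are finitely many disjoint small stars $O_v\subset S$ with the following properties. Each $B_v=c^{-1}(O_v)$ is an acyclic homology manifold, and $(\inte B_v)^{\reg}$ contains an acyclic $2$-complex $K_v$. The groups $\pi_1K_v$ normally generate the kernel of $\pi_1S'^{\reg}\to\pi_1S$. In particular, this kernel is strongly perfect.
\end{lem}
\begin{proof}
Make $c$ simplicial, and let $O_v$ be the second derived star of the vertex $v$. Then $B_v$ is a regular neighbourhood of $c^{-1}(v)$, so it is acyclic. The group $\pi_1(\inte B_v)^{\reg}$ is therefore finitely generated and perfect. Choose $K_v$ so that $\pi_1K_v$ maps onto it.

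The regular parts of the preimages of the open vertex stars form an open cover of $S'^{\reg}$. Its nerve is $S$, and all nonempty intersections are connected. By van Kampen's theorem, the fundamental groups of its members normally generate the kernel. The member corresponding to $v$ contains $(\inte B_v)^{\reg}$, and the inclusion is a homotopy equivalence.
\end{proof}

\subsection{Arc spines}
The following construction is essentially that of \cite{AG1}.

\begin{lem}\label{repair}
{\rm(1)} Let $L$ be a closed homology manifold of dimension at least $5$ with the homology of a sphere. Then $L$ bounds a collapsible homology manifold $A(L)$, with collared boundary, in which all interior links are simply connected.

{\rm(2)} Suppose that $Y$ collapses onto $Y_0$. Replace small stars of finitely many points of $Y-Y_0$ by collapsible polyhedra with the same frontiers. Then the result collapses onto $Y_0$.
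\end{lem}
\begin{proof}
(1) Choose an acyclic $2$-complex in $L^{\reg}$ whose group maps onto $\pi_1L$. Let $L_1$ be its regular neighbourhood, $\Sigma=\partial L_1$, and $L_0=L-\inte L_1$. Both $L_i\cup C\Sigma$ are simply connected and have the homology of spheres. Glue the cones on these two spaces along $C\Sigma$. The second cone collapses onto $C\Sigma$, so the union is collapsible. Every interior link, other than those of the two apexes, is a suspension.

(2) Triangulate so that the collapse is simplicial and the points are vertices. The truncated simplices are convex cells, and we collapse them in the old order. When the turn of a replaced vertex comes, only one edge is left at it. The inserted polyhedron is then attached at a single point, onto which it collapses.
\end{proof}

To \emph{repair} a homology manifold is to replace small stars $CL$ by $A(L)$, at the finitely many interior vertices whose link $L$ is not simply connected. A closed homology $m$-manifold $S$ becomes a topological manifold $S^r$. A cobordism whose ends are collared topological manifolds also becomes a topological manifold, and a collapse onto one end persists.

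There are PL acyclic homotopy equivalences $S^r\to S$ and $S\to S^r$, inverse to each other up to homotopy. The first is given by Lemma \ref{crush}. For the second, attach to $S^r\times I$ the cones on $A(L)\cup CL$ along $A(L)$, and apply Lemma \ref{cyl}(2).

\section{Plus constructions}

\subsection{Changing the cross-sections}
We call a map of connected complexes a \emph{plus map} if its homotopy fibre is acyclic. Equivalently, it is a homology equivalence with all local coefficients on the target. Plus maps are epimorphisms in the homotopy category, and are determined by their source and their perfect kernel on $\pi_1$.

For a plus cobordism, duality shows that $\rho\colon N'\to N$ is a plus map and a simple $\Z[\pi_1N]$-homology equivalence. Given $N'$ of dimension at least $5$, every epimorphism with perfect kernel from $\pi_1N'$ onto a finitely presented group is realized by a plus cobordism. This cobordism is unique relative to $N'$; see \cite{Ha} and \cite[\S3]{AF1}.

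\begin{lem}\label{recut}
Let $M$ have a decomposition \eqref{dec}.
\begin{enumerate}
\item Suppose that the fundamental group at infinity is represented by a sequence of epimorphisms of finitely presented groups with perfect kernels. Then \eqref{dec} can be chosen so that the $\pi_1N_j$ form a subsequence of it.
\item Suppose that the end is pro-homotopy equivalent to a sequence of plus maps $c_j\colon S_j\to S_{j-1}$ of finite complexes. After passing to a subsequence, \eqref{dec} can be chosen so that there are homotopy equivalences $f_j\colon S_j\to N_j$ with $\rho_jf_j\simeq f_{j-1}c_j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Pass to subsequences which interleave as $\pi_1N_j\leftarrow G_j\leftarrow\pi_1N_{j+1}\leftarrow G_{j+1}$. All arrows are onto. The kernel of $\pi_1N_{j+1}\to G_j$ is the image of $\ker(G_{j+1}\to G_j)$, so it is perfect. By existence and uniqueness of plus cobordisms, $W_{j+1}$ splits into two plus cobordisms along a manifold $N_j^*$ with group $G_j$. Take the $N_j^*$ as new cross-sections.

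(2) Now we have a sequence $N_j\leftarrow S_j\leftarrow N_{j+1}\leftarrow\cdots$ in which any two consecutive arrows compose to a plus map. Consider three consecutive arrows, with coefficients taken from the last target. The middle arrow is both injective and surjective on homology, so the last arrow is bijective. Hence every arrow is a plus map. Construct $N_j^*$ as in (1). Then $S_j\simeq N_j^*$ under $N_{j+1}$. These equivalences are compatible because plus maps are epimorphisms.
\end{proof}

\subsection{Homology surgery}
Let $H\to G$ be an epimorphism of finitely presented groups. Write $\Gamma_d$ for the Cappell--Shaneson group $\Gamma^s_d(\Z H\to\Z G)$. All orientation characters below are trivial.

\begin{prop}[\cite{CaS}]\label{CS}
Let $(X,\partial X)$ be a finite simple Poincar\'e pair over $\Z G$, of dimension $d\geq6$, with $\pi_1X=H$. Let $u$ be a degree one PL normal map to $X$ which is a simple $\Z G$-homology equivalence on the boundary.
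\begin{enumerate}
\item There is an obstruction in $\Gamma_d$ which vanishes if and only if $u$ is normally cobordant, relative to the boundary, to a simple $\Z G$-homology equivalence.
\item Suppose that $u$ is such an equivalence and is bijective on $\pi_1$. Then every element of $\Gamma_{d+1}$ is the obstruction of a normal cobordism, relative to the boundary, from $u$ to another such equivalence.
\end{enumerate}
\end{prop}

The equivalence in (1) is obtained from a $\lfloor d/2\rfloor$-connected map by surgeries in the middle dimension. So it is $2$-connected, and it is bijective on $\pi_2$ if $d\geq 7$. The surgeries used in (2) preserve these properties.

\begin{prop}[\cite{Ha,Sm,Vo}]\label{gamma}
If the kernel of $H\to G$ is strongly perfect, the natural map $\Gamma_d\to L^s_d(G)$ is bijective for every $d$.
\end{prop}

We recall how this follows from \cite{Vo}. Vogel identifies $\Gamma^h_d$ with $L^h_d(\Lambda)$, where $\Lambda$ is obtained from $\Z H$ by inverting the matrices which become invertible over $\Z G$. Let $x_1,\dots,x_r$ generate a perfect subgroup which normally generates the kernel. Its augmentation ideal $J$ satisfies $J=J^2$. So the column $t=(x_i-1)$ satisfies $t=at$ for some matrix $a$ over $J$. As $1-a$ is invertible over $\Lambda$, we get $t=0$ in $\Lambda$, and hence $\Lambda=\Z G$. Comparing Rothenberg sequences gives the result for the decoration $s$.

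We use three more standard facts \cite{CaS,KS,Wa3}.
\begin{itemize}
\item If a normal map with target group $G$ is obtained by gluing $u$ to a simple $\Z G$-homology equivalence, its Wall obstruction is the image of the obstruction of $u$.
\item The stable normal bundle of a manifold descends along any integral homology equivalence, since $B\mathrm{PL}$ and $B\mathrm{TOP}$ are simple spaces. So such an equivalence is a normal map.
\item If the target has the homology of $S^m$, its PL or topological normal invariants form the group $L_m(\Z)$. For a homology cobordism between homology $m$-spheres, relative to its boundary, they form $L_{m+1}(\Z)$. In both cases they are detected by the simply connected surgery obstruction, and can be changed at will by connected sum with closed PL manifolds.
\end{itemize}

\section{Necessary conditions for CAT(0) metrics}

\begin{prop}\label{necessary}
If an open $n$-manifold $M$ carries a polyhedral CAT(0) metric, then its end is of PL acyclic type.
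\end{prop}
\begin{proof}
Take an arborescent triangulation, by Proposition \ref{AF}. We claim that if a finite subcomplex $P$ collapses onto $P'$, then the second derived neighbourhood of $P$ collapses onto that of $P'$.

The neighbourhood of $P$ is the union, over the simplices $\sigma$ of $P$, of the second derived stars $H_\sigma$ of their barycentres. We have $H_\sigma\cong\sigma^0\times C\lk(\sigma)$, where $\sigma^0$ is a ball. Suppose that $P-P'$ consists of $\sigma$ and its free facet $\tau$. Then $H_\tau$ meets the other stars in
\[ (\partial\tau^0\times C\lk(\tau))\cup(\tau^0\times D),\]
where $D\subset\lk(\tau)$ is a star of a vertex. As $C\lk(\tau)$ collapses onto $D$, the star $H_\tau$ collapses onto this set. After that, $H_\sigma$ meets the remaining stars in $\beta\times C\lk(\sigma)$, for a codimension zero ball $\beta\subset\partial\sigma^0$. It collapses onto this set, and the claim follows.

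We obtain an exhaustion of $M$ by regular neighbourhoods $M_j\subset\inte M_{j+1}$, such that $M_{j+1}-\inte M_j$ collapses onto $\partial M_j$. The $\partial M_j$ are closed homology manifolds, and $M-\inte M_j$ deformation retracts onto $\partial M_j$. By Lemma \ref{cyl}(2), the bonding maps $\partial M_{j+1}\to\partial M_j$ are homotopic to PL acyclic maps.
\end{proof}

Together with \cite[Theorem 1]{AF1}, this proves (1)$\Rightarrow$(3) in Theorem \ref{main}. The implication (2)$\Rightarrow$(1) is clear.

\section{Collapses from handles}

In this section we prove Theorem \ref{scob}. Put $G=\pi_1S$.

\subsection{The cobordism $Y_c$}
Take $O_v$, $B_v$ and $K_v$ from Lemma \ref{kernel}. Since $K_v$ is acyclic, its regular neighbourhood is parallelizable. By uniqueness of stable thickenings \cite{Wa1}, this neighbourhood has the form $Q_v\times D^{m-4}$. Here $Q_v$ is an acyclic $4$-dimensional handlebody with handles of index at most $2$. The group of the homology $3$-sphere $\Theta_v=\partial Q_v$ maps onto $\pi_1Q_v$.

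The boundary of the homology manifold $CQ_v\times D^{m-4}$ is the union of $Q_v\times D^{m-4}$ and
\[ \Omega_v=(C\Theta_v\times D^{m-4})\cup(CQ_v\times S^{m-5}). \]
Since $CQ_v$ collapses onto $C\Theta_v$, the product $CQ_v\times D^{m-4}$ collapses onto $\Omega_v$. In particular $\Omega_v$ is a contractible homology manifold, with the same boundary as $Q_v\times D^{m-4}$.

Let $S^\sharp$ be obtained from $\wt S$ by replacing each $Q_v\times D^{m-4}$ with $\Omega_v$. The modified $B_v$ are still acyclic. By Lemma \ref{crush} there is a PL acyclic map $S^\sharp\to S$ which agrees with $c$ outside them. Let $Y_0$ be its simplicial mapping cylinder, with a collar added at each end. Attach each $CQ_v\times D^{m-4}$ to $Y_0$ along $\Omega_v$. This restores $\wt S$ as the upper boundary. Add a collar there, and repair the result to get $Y_c$.

By Lemmas \ref{cyl} and \ref{repair}, $Y_c$ is a topological manifold which collapses onto $S$. The induced map $\wt S\to S$ agrees with $c$ outside the $B_v$ and sends $B_v$ into the contractible set $O_v$. It is therefore homotopic to $c$.

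\subsection{Reduction to two indices}
Let $Y$ be as in the theorem. By Lemma \ref{repair}(2) we may ignore the repairs. The attaching spheres have dimension at most $m-3$, so they can be moved off the $2$-complexes $K_v$. We may thus assume that the handles are attached to the interior of
\[ R=\wt S^{\reg}-\bigcup_v\inte(Q_v\times D^{m-4})\ \subset\ S^\sharp .\]
Collapse the upper collar of $Y_c$ away from the handles, and then collapse each $CQ_v\times D^{m-4}$ onto $\Omega_v$. What remains is PL homeomorphic to $Y_0$ with the handles attached. It suffices to show that $S^\sharp\times I$ with these handles collapses onto $S^\sharp\times0$.

A \emph{level} is the manifold $L$ obtained from $R$ by the surgeries given by an initial segment of the handles. We write $\overline L=L\cup(S^\sharp-R)$ for the corresponding closed polyhedron. Every level has the following property:
\begin{itemize}
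\item[$(*)$] the map $\pi_1L\to G$ is onto, and its kernel is normally generated by loops in the submanifolds $\Theta_v\times\{z\}$ of $\partial L$, with $z\in \inte D^{m-4}$.
\end{itemize}
For $R$ this is Lemma \ref{kernel}, because $\pi_1R=\pi_1\wt S^{\reg}$. It passes from one level to the next, since each attaching sphere has codimension at least $3$ and each belt sphere has codimension at least $2$.

The handle chain complex over $\Z G$ is acyclic and has zero torsion. By $(*)$, handles can be slid along any element of $G$. We arrange the handles in successive \emph{blocks}. A block consists of $k$-handles and $(k+1)$-handles, with $2\leq k\leq m-3$, whose incidence matrix over $\Z G$ is the identity.

To do so, let $k$ be the lowest index, and suppose first that $k\leq m-4$. Each $k$-handle is the boundary of a $(k+1)$-chain. Create a cancelling pair of handles of indices $k+1$ and $k+2$, and slide the new $(k+1)$-handle so as to add this chain to it. The $k$-handles and the new $(k+1)$-handles form a block. The remaining complex is acyclic with zero torsion, and we continue with it. At the end only the indices $m-3$ and $m-2$ are left. As the torsion vanishes, stabilization and slides make their matrix the identity.

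These operations preserve the PL homeomorphism type. It remains to collapse a single block onto its lower boundary.

\subsection{The Whitney trick through the singular set}
Let $T$ be the level below the block, and let $L$ be the level between its $k$-handles and its $(k+1)$-handles. In $L$ we have the union $\mathcal A$ of the attaching $k$-spheres $\mathcal A_j$, and the union $\mathcal B$ of the belt $(m-k)$-spheres $\mathcal B_i$. We make them transverse. Except for one point of each $\mathcal A_i\cap\mathcal B_i$, the intersection points fall into pairs whose Whitney circles are trivial in $G$. Choose these circles to be disjoint.

\begin{lem}\label{whitney}
There is a disjoint union $\mathcal W$ of PL $(k+1)$-balls in $\overline L$ with the following properties. Each ball meets $\mathcal A$ in a $k$-ball of its boundary. Let $\mathcal A'$ be obtained from $\mathcal A$ by replacing these $k$-balls with the complementary ones. Then $\mathcal A'_j$ misses $\mathcal B_i$ for $i\neq j$, and $\mathcal A'_i$ meets $\mathcal B_i$ transversally in one point.
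\end{lem}
\begin{proof}
The complement $L-\mathcal B$ is the complement in $T$ of spheres of codimension at least $3$. The codimension of $\mathcal A$ is also at least $3$. Hence $\pi_1(L-\mathcal A-\mathcal B)=\pi_1T$. Push each Whitney circle off $\mathcal A\cup\mathcal B$ in the usual way. By $(*)$ for $T$, it becomes a product of conjugates of knots $\gamma\times\{z\}$, with $\gamma\subset\Theta_v$. We use a different point $z$ for every knot. The Whitney circles and these knots then cobound planar surfaces in $L$. By general position the surfaces are embedded and disjoint, their interiors miss $\mathcal A\cup\mathcal B$, and they meet $\partial L$ only in the knots.

We pass to an auxiliary PL manifold $L^*$. For each knot choose a tubular neighbourhood $\gamma\times D^2\subset\Theta_v$ and a ball $Z\subset \inte D^{m-4}$ around $z$. Take these balls to be disjoint. Attach to $L$ a $2$-handle $D^2\times(D^2\times Z)$ along $\gamma\times D^2\times Z$. We identify
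\[ D^2\times 0\times Z\qquad\text{with}\qquad C\gamma\times Z\ \subset\ C\Theta_v\times D^{m-4}\ \subset\ \Omega_v .\]
The union of $L$ with these sets is then a subpolyhedron of both $L^*$ and $\overline L$. It suffices to find the balls inside it.

In $L^*$, the planar surfaces and the cores of the $2$-handles form genuine Whitney discs $\Delta$. Since $m-k\geq3$, each has a standard Whitney neighbourhood \cite[Chapter 5]{RS}. This is a product of a planar region with $I^{k-1}\times I^{m-k-1}$. In it, $\mathcal A$ is an arc times $I^{k-1}$, and $\mathcal B$ is an arc times $I^{m-k-1}$. The Whitney move pushes $\mathcal A$ across a ball $\Delta_+\times I^{k-1}\times0$, where $\Delta_+$ is a slight enlargement of $\Delta$. These balls have the required properties in $L^*$.

Near the centre of each core we have two charts for the pair $(L^*,\Delta)$: the Whitney chart and the chart given by the $2$-handle. By the disc theorem for pairs \cite[Chapter 4]{RS}, an isotopy of the pair makes them agree near the centre. We can arrange that the factor $I^{k-1}$ goes into $0\times Z$, because
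\[ k-1\leq m-4=\dim Z. \]
Now shrink $I^{k-1}$, and stretch a small disc around the centre over the whole core. After this, the ball meets the $2$-handle only in $D^2\times0\times Z$, as required.
\end{proof}

The passage from $\mathcal A$ to $\mathcal A'$ need not come from an ambient PL isotopy of $\overline L$. This does not matter for collapsing.

\subsection{The collapse}
Let $Y_k$ be $\overline T\times I$ with the $k$-handles attached. The block is $Y_k\cup(\overline L\times[0,2])$, with the $(k+1)$-handles attached along $\mathcal A\times2$. Collapse these handles onto their cores, and then collapse $\overline L\times[0,2]$ onto
\[(\overline L\times0)\cup\big((\mathcal A\cup\mathcal W)\times[0,2]\big).\]
Next, collapse $\mathcal W\times[1,2]$ onto $(\mathcal W\times1)\cup((\mathcal W\cap\mathcal A)\times[1,2])$. Then collapse $\mathcal W\times[0,1]$ from its free faces $(\mathcal W\cap\mathcal A)\times[0,1]$. We are left with $Y_k$ and
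\[ (\mathcal A'\times[0,1])\cup(\mathcal W\times1)\cup(\mathcal A\times[1,2])\cup\text{cores}. \]
This set is a disjoint union of PL $(k+1)$-balls $e_j$, attached to $Y_k$ along the spheres $\mathcal A'_j$.

Let $D^k\times D^{m+1-k}$ be a thin neighbourhood of the cocore of the $j$-th $k$-handle. By Lemma \ref{whitney}, it meets $e_j$ in a disc $D^k\times\{y\}$ and misses the other balls. Collapse it onto $(\partial D^k\times D^{m+1-k})\cup(D^k\times\{y\})$. The disc $D^k\times\{y\}$ is now a free face of $e_j$, so $e_j$ collapses from it. Once this is done for every $j$, the remainder collapses onto $\overline T\times 0$. This proves Theorem \ref{scob}.\qed

\section{CAT(0) metrics from homotopy data}

When we write a triangulated homology sphere as $E\cup U$, we mean that $U$ is a compact connected codimension zero PL submanifold of the regular part. The set $E$ is the closure of its complement, and may be empty. Maps defined on $U$ are the identity on $\partial U$. We extend them by the identity on $E$ without changing their names.

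\subsection{Realizing a cross-section}

\begin{prop}\label{top}
Let $\wt S=E\cup U$ be a triangulated homology $m$-sphere. Let $X\supset\partial U$ be a finite complex and $u\colon U\to X$ a homology equivalence. Let $f\colon E\cup X\to N'$ be a simple homotopy equivalence to a closed topological $m$-manifold. Assume that $\pi_1X\to\pi_1N'$ is onto with strongly perfect kernel. Then $u$ is normally cobordant, relative to $\partial U$, to a $2$-connected map $u'\colon U'\to X$ such that $fu'\colon E\cup U'\to N'$ is homotopic to a homeomorphism.
\end{prop}
\begin{proof}
Put $G'=\pi_1N'$. Since $E\cup X$ is a simple Poincar\'e complex and $E$ is a manifold, $(X,\partial U)$ is a simple Poincar\'e pair over $\Z G'$. The homology equivalence $fu$ has zero simply connected surgery obstruction. As $N'$ is a homology sphere, $fu$ is normally cobordant to the identity, and so its obstruction in $L^s_m(G')$ vanishes. By Propositions \ref{CS} and \ref{gamma}, $u$ is normally cobordant to a $2$-connected simple $\Z G'$-homology equivalence $u'$.

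By van Kampen's theorem $fu'$ is bijective on $\pi_1$. Hence it is a simple homotopy equivalence. Its normal invariant is trivial, so its class in the structure set of $N'$ lies in the orbit of the identity under $L^s_{m+1}(G')$. By Propositions \ref{CS}(2) and \ref{gamma}, the action of any element of this group can be realized by changing $u'$. We may therefore make the class trivial. The s-cobordism theorem completes the proof.
\end{proof}

\subsection{Realizing a plus cobordism}

\begin{prop}\label{step}
Let $S$, $\wt S=E\cup U$ and $S'=E\cup U'$ be triangulated homology $m$-spheres, and put $G=\pi_1S$. Let $c\colon\wt S\to S$ be PL acyclic, and let $(W;S,S')$ be a topological plus cobordism inducing $\rho\colon S'\to S$. Suppose given a finite complex $X\supset\partial U$, a simple $\Z G$-homology equivalence $\varphi\colon E\cup X\to S$, and maps $u\colon U\to X$ and $u'\colon U'\to X$, such that:
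\begin{enumerate}
\item $\varphi u\simeq c$ and $\varphi u'\simeq\rho$;
\item $u$ and $u'$ are normally cobordant relative to $\partial U$;
\item $u$ is onto on $\pi_1$, and $u'$ is $2$-connected;
\item $\pi_1X\to G$ is onto with strongly perfect kernel.
\end{enumerate}
Then $W$ is homeomorphic, relative to its boundary, to a polyhedron which collapses onto $S$.
\end{prop}
\begin{proof}
Both $c$ and $\rho$ are induced by plus cobordisms, so they are simple $\Z G$-homology equivalences. By (1), so are $u$ and $u'$. In particular $(X,\partial U)$ is a simple Poincar\'e pair over $\Z G$.

Let $V\to X\times I$ be a normal cobordism from $u$ to $u'$, which we make bijective on $\pi_1$. Form the triangulated manifold
\[ Y(V)=Y_c\cup_{\wt S}\big((E\times I)\cup V\big). \]
Its boundary is $S\sqcup S'$. By (1), the retraction of $Y_c$ and the map $\varphi$ fit together to give a retraction $Y(V)\to S$ which is homotopic to $\rho$ on $S'$. We can therefore deform it to a map $Y(V)\to W$ which is the identity on the boundary. Since $\pi_1U\to\pi_1V$ is onto, this map is bijective on $\pi_1$. It is a degree one normal map, because the bundle over $E\cup X$ descends along the homology equivalence $\varphi$.

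After a connected sum of $V$ with a closed PL manifold, we may assume that the normal invariant of $Y(V)\to W$ is trivial. Then its obstruction in $L^s_n(G)$ vanishes. By Proposition \ref{gamma}, so does the obstruction of $V\to X\times I$ in $\Gamma_n$. Surgery in the interior makes $V\to X\times I$ a simple $\Z G$-homology equivalence. Since $n\geq7$, we can take it to be bijective on $\pi_1$ and $\pi_2$.

Now $Y(V)\to W$ is a simple homotopy equivalence with trivial normal invariant. As in the previous proof, we change $V$ by an element of $\Gamma_{n+1}\cong L^s_{n+1}(G)$ to make this structure trivial. Thus $Y(V)$ is homeomorphic to $W$ relative to the boundary.

By (3), the pair $(V,U')$ is $2$-connected and the pair $(V,U)$ is $1$-connected. Handle trading \cite{Wa2} gives a handle decomposition of $V$ on $U$ with indices between $2$ and $n-3=m-2$. So $Y(V)$ is obtained from $Y_c$ by attaching such handles to $\wt S^{\reg}$. The inclusion $S\subset Y(V)\cong W$ is a simple homotopy equivalence. By Theorem \ref{scob}, $Y(V)$ collapses onto $S$.
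\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
It remains to prove (3)$\Rightarrow$(2). Let $(S_j,c_j)$ represent the end. The $S_j$ have the homology of $S^m$, because $M$ is contractible. Replacing $c_j$ by the composition
\[ S_j^r\to S_j\to S_{j-1}\to S_{j-1}^r, \]
we may assume that they are topological manifolds. Apply Lemma \ref{recut}(2) to get a decomposition \eqref{dec} and compatible homotopy equivalences $f_j\colon S_j\to N_j$.

The complement of an open ball in $M_0$ is a plus cobordism based on $S^m$. By Lemma \ref{crush}, any homology sphere has a PL acyclic map to $S^m$. After adding one term to both sequences, we may thus assume that $M_0$ is a ball and $S_0=N_0=S^m$.

We choose regular neighbourhoods $U_j\subset S_j^{\reg}$ of $2$-complexes, with $\pi_1U_j\cong\pi_1S_j^{\reg}$, as follows. Once $U_j$ is chosen, use Lemma \ref{cyl} to change $c_{j+1}$ within its homotopy class so that it is the identity over $U_j$. Then choose $U_{j+1}$ to contain this copy of $U_j$ in its interior. Write $S_j=E_j\cup U_j$.

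We construct by induction:
\begin{itemize}
\item a PL manifold $U_j^*$ with boundary $\partial U_j$, and a map $u_j\colon U_j^*\to U_j$ which is bijective on $\pi_1$;
\item an identification of $S_j^*=E_j\cup U_j^*$ with $N_j$, by a homeomorphism homotopic to $f_ju_j$;
\item for $j\geq1$, a polyhedral structure on $W_j$, with boundary $S^*_{j-1}\sqcup S_j^*$, which collapses onto $S^*_{j-1}$.
\end{itemize}
Start with $U_0^*=U_0$, and suppose that stage $j$ is complete. Then $u_j\colon S^*_j\to S_j$ is a homotopy equivalence, so $u_j\colon U_j^*\to U_j$ is a homology equivalence. In $S_{j+1}$, replace $U_j$ by $U_j^*$. This gives
\[ \wt S=E_{j+1}\cup U,\qquad U=(U_{j+1}-\inte U_j)\cup U_j^* .\]
The map $c_{j+1}$ and the identity of $U_j^*$ define a PL acyclic map $c\colon\wt S\to S_j^*$. The map $u_j$ extends to a homology equivalence $u\colon U\to U_{j+1}$, which is bijective on $\pi_1$ by van Kampen's theorem. Under the identification $S_j^*=N_j$ we have
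\[ c\simeq f_jc_{j+1}u\simeq\rho_{j+1}f_{j+1}u .\]

We next correct the torsion of $f_{j+1}$. Represent it by an invertible matrix over $\Z[\pi_1S_{j+1}]$, and lift this matrix to $\Z[\pi_1U_{j+1}]$. Wedge $2$-spheres to $U_{j+1}$, and attach $3$-cells to them according to the lifted matrix. The resulting complex $X$ retracts onto $U_{j+1}$, and the composition
\[ f\colon E_{j+1}\cup X\to S_{j+1}\to N_{j+1} \]
is a simple homotopy equivalence.

The group $\pi_1X=\pi_1S_{j+1}^{\reg}$ maps onto $\pi_1S_{j+1}$ and onto $\pi_1S_j$. Both kernels are strongly perfect, by Lemma \ref{kernel} applied to the identity and to $c_{j+1}$. Proposition \ref{top} provides $u'\colon U'\to X$ and a homeomorphism $E_{j+1}\cup U'\cong N_{j+1}$ homotopic to $fu'$. Put $U^*_{j+1}=U'$, and let $u_{j+1}$ be $u'$ followed by the retraction. Proposition \ref{step} applies with $\varphi=\rho_{j+1}f$, and gives the polyhedral structure on $W_{j+1}$. This completes the induction.

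We have made $M$ into a polyhedron, exhausted by compact subpolyhedra each of which collapses onto the previous one, starting from a ball. Triangulate it with the $W_j$ as subcomplexes. A polyhedral collapse becomes simplicial after stellar subdivisions, and stellar subdivisions preserve simplicial collapses \cite[Chapter III]{Ze}. Treat $M_0,W_1,W_2,\dots$ in turn. Each piece is subdivided only finitely often, so we obtain an arborescent triangulation of $M$. Proposition \ref{AF} finishes the proof.\qed

\begin{proof}[Proof of Corollary \ref{inv}]
Inward tameness, perfect semistability of the fundamental group at infinity, and PL acyclic type are proper homotopy invariants. So $M$ has all three. By \cite{GT}, $M$ is then pseudo-collarable if and only if $\sigma_\infty(M)=0$, and Theorem \ref{main} applies. Both $\sigma_\infty$ and $\tau_\infty$ are invariants of infinite simple homotopy type \cite{ChS}.
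\end{proof}

\section{Variations}

\subsection{Filling homology spheres}
A group is \emph{locally perfect} if each finite subset lies in a finitely generated perfect subgroup. A strongly perfect subgroup is locally perfect, since finitely many conjugates of a perfect group generate a perfect group.

A perfect central extension $\wt P$ of a locally perfect group $P$ is also locally perfect. Indeed, write finitely many given elements as products of commutators. Put the images of the entries in a finitely generated perfect subgroup of $P$. The commutator subgroup of its preimage is finitely generated and perfect, and contains the given elements.

\begin{prop}[Hausmann--Vogel \cite{HV}]\label{HV}
Let $F$ be an acyclic complex with locally perfect fundamental group, and let $\Sigma$ be a PL homology $(k-1)$-sphere, $k\geq5$. Every map $\Sigma\to F$ extends over some compact acyclic PL $k$-manifold bounded by $\Sigma$.
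\end{prop}

This is the lifting theorem of \cite{HV}, applied to a contractible manifold bounded by $\Sigma$ (see \cite{Ke}) and to the contractible space $F^+$.

\subsection{Sections over the $4$-skeleton}

\begin{prop}\label{section}
Let $(W;N,N')$ be a plus cobordism between PL homology $m$-spheres. Suppose that $P=\ker(\pi_1N'\to\pi_1N)$ is strongly perfect, and that condition {\rm(a)} or {\rm(b)} of Theorem \ref{four} holds. Then $W$ is homeomorphic, relative to its boundary, to a polyhedron which collapses onto $N$.

Conversely, if such a polyhedron exists, then $\rho$ has a homotopy section over the $2$-skeleton of $N$.
\end{prop}
\begin{proof}
The converse follows from Lemma \ref{cyl}(3). For the direct statement put $G=\pi_1N$.

\emph{Step 1.} We find a finite complex $X$, obtained from $N'$ by attaching cells of dimension at least $3$, and an extension $\varphi\colon X\to N$ of $\rho$. The map $\varphi$ will be a simple $\Z G$-homology equivalence with a homotopy section over the $4$-skeleton. In case (a) we take $X=N'$.

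In case (b), let $F$ be the homotopy fibre of $\rho$. The $G$-cover of $N'$ has fundamental group $P$ and second homology $\pi_2N$. By Hopf's theorem, the cokernel of $\pi_2N'\to\pi_2N$ is $H_2(P)=0$. So $\pi_1F=P$. The splitting gives a map from the $2$-skeleton of $N$ to $N'$. Since $\rho$ is onto on $\pi_2$, it can be corrected on the $2$-cells to become a homotopy section.

Let $K$ be a finite acyclic $2$-complex and let $K\vee S^k\to F$ be a map, with $k\geq2$. Attach $K\times S^k$ to $N'$ along $K\vee S^k$, and extend $\rho$ using the given null-homotopy in $N$. The new cells have dimension at least $3$. Their chain complex over $\Z G$ is induced from an acyclic complex over $\Z$, so it is acyclic with zero torsion. The new homotopy fibre is still acyclic with group $P$, and in it $\pi_1K$ acts trivially on the class of $S^k$.

Repeat this countably many times, for all such maps. As $P$ is locally perfect, we obtain $X_\infty\to N$ whose homotopy fibre $F_\infty$ is acyclic, with $P$ acting trivially on its higher homotopy groups. The spectral sequence of its universal cover gives first $\pi_2F_\infty\cong H_3(P)=0$, and then $\pi_3F_\infty\cong H_4(P)=0$. The section therefore extends over the $4$-skeleton. By compactness it does so in a finite stage $X$.

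\emph{Step 2.} We construct a PL homology sphere $\wt N$, a PL acyclic map $c\colon\wt N\to N$, and a lift $u\colon\wt N\to X$ of $c$. Regard $\varphi$ as a fibration, and now let $F$ denote its fibre. The group $\pi_1F$ is a perfect central extension of $P$, so it is locally perfect.

We replace each simplex $\sigma$ of $N$ by an acyclic PL manifold $\wt\sigma$ of the same dimension, in order of increasing dimension. For $\dim\sigma\leq4$ we keep $\sigma$ and use the section. For $\dim\sigma\geq5$, the manifolds replacing the proper faces of $\sigma$ form a PL homology sphere $\Sigma$. It comes with a PL acyclic map to $\partial\sigma$ and a lift of this map. The fibration is trivial over $\sigma$, so the lift amounts to a map $\Sigma\to F$. Proposition \ref{HV} gives $\wt\sigma$ and an extension to $F$, and Lemma \ref{crush} gives a PL acyclic map $\wt\sigma\to\sigma$.

The union $\wt N$ of the $\wt\sigma$ is a PL manifold. Indeed, by collaring, an interior point of $\wt\sigma$ has a neighbourhood $\R^{\dim\sigma}\times C\lk(\sigma)$.

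We can make $u$ onto on $\pi_1$. The group $\pi_1\wt N$ already maps onto $G$, and $\pi_1X$ is finitely generated. So there is an acyclic $2$-complex $K\to F$ such that the images of $\pi_1K$ and $\pi_1\wt N$ generate $\pi_1X$. The boundary of an $(m+1)$-dimensional thickening of $K$ is a homology sphere whose group maps onto $\pi_1K$. Add it by connected sum to a top dimensional $\wt\sigma$, and apply Lemma \ref{crush} again.

\emph{Step 3.} The map $u$ and the inclusion $u'\colon N'\to X$ are homology equivalences, and $X$ has the homology of $S^m$. Both have zero simply connected surgery obstruction, so they are normally cobordant. The map $u'$ is $2$-connected. Proposition \ref{step} now applies with $E=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
The complement of an open ball in $M_0$ is a plus cobordism based on $S^m$. Its kernel is finitely generated and perfect, and it satisfies (a). Fix PL structures on the $N_j$, and apply Proposition \ref{section} to this cobordism and to every $W_j$. Then conclude as at the end of \S\ref{proofmain}.
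\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
Necessity is \cite[Theorem 1]{AF1}. For sufficiency, note that the hypotheses on the sequence of groups pass to subsequences. For the homology of the kernels this follows from the Hochschild--Serre spectral sequence. For strong perfectness it follows by lifting perfect subgroups along the splittings. By Lemma \ref{recut}(1) we may then assume that every cobordism in \eqref{dec} satisfies (b), and Theorem \ref{four} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} K. Adiprasito and B. Benedetti, \emph{Collapsibility of CAT(0) spaces}, Geom. Dedicata 206 (2020), 181--199.

\bibitem{AF1} K. Adiprasito and L. Funar, \emph{CAT(0) metrics on contractible manifolds}, arXiv:1512.06403.

\bibitem{AF2} K. Adiprasito and L. Funar, \emph{Polyhedral CAT(0) metrics on locally finite complexes}, arXiv:2404.14878.

\bibitem{ADG} F. Ancel, M. Davis and C. Guilbault, \emph{CAT(0) reflection manifolds}, in: Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

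\bibitem{AG1} F. Ancel and C. Guilbault, \emph{Compact contractible $n$-manifolds have arc spines $(n\geq5)$}, Pacific J. Math. 168 (1995), 1--10.

\bibitem{AG2} F. Ancel and C. Guilbault, \emph{Interiors of compact contractible $n$-manifolds are hyperbolic $(n\geq5)$}, J. Differential Geom. 45 (1997), 1--32.

\bibitem{Ca} J. Cannon, \emph{Shrinking cell-like decompositions of manifolds. Codimension three}, Ann. of Math. 110 (1979), 83--112.

\bibitem{CaS} S. Cappell and J. Shaneson, \emph{The codimension two placement problem and homology equivalent manifolds}, Ann. of Math. 99 (1974), 277--348.

\bibitem{ChS} T. Chapman and L. Siebenmann, \emph{Finding a boundary for a Hilbert cube manifold}, Acta Math. 137 (1976), 171--208.

\bibitem{Co} M. Cohen, \emph{Simplicial structures and transverse cellularity}, Ann. of Math. 85 (1967), 218--245.

\bibitem{DT} R. Daverman and F. Tinsley, \emph{Laminations, finitely generated perfect groups, and acyclic maps}, Michigan Math. J. 33 (1986), 343--351.

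\bibitem{DJ} M. Davis and T. Januszkiewicz, \emph{Hyperbolization of polyhedra}, J. Differential Geom. 34 (1991), 347--388.

\bibitem{GS} D. Galewski and R. Stern, \emph{Classification of simplicial triangulations of topological manifolds}, Ann. of Math. 111 (1980), 1--34.

\bibitem{Gr} M. Gromov, \emph{Hyperbolic manifolds, groups and actions}, in: Riemann Surfaces and Related Topics, Ann. of Math. Stud. 97, 1981, 183--213.

\bibitem{Gu} C. Guilbault, \emph{Manifolds with non-stable fundamental groups at infinity}, Geom. Topol. 4 (2000), 537--579.

\bibitem{GT} C. Guilbault and F. Tinsley, \emph{Manifolds with non-stable fundamental groups at infinity, III}, Geom. Topol. 10 (2006), 541--556.

\bibitem{Ha} J.-C. Hausmann, \emph{Homology sphere bordism and Quillen plus construction}, in: Algebraic K-theory, Lecture Notes in Math. 551, Springer, 1976, 170--181.

\bibitem{HV} J.-C. Hausmann and P. Vogel, \emph{The plus construction and lifting maps from high dimensional manifolds}, Proc. Sympos. Pure Math. 32, Part 1 (1978), 67--76.

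\bibitem{Ke} M. Kervaire, \emph{Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. 144 (1969), 67--72.

\bibitem{Ki} D. Kim, \emph{Proper homotopy nonrigidity of open contractible manifolds}, arXiv:2607.18093.

\bibitem{KS} R. Kirby and L. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Ann. of Math. Stud. 88, 1977.

\bibitem{LNS} A. Lytchak, K. Nagano and S. Stadler, \emph{CAT(0) 4-manifolds are Euclidean}, Geom. Topol. 28 (2024); arXiv:2109.09438.

\bibitem{RS} C. Rourke and B. Sanderson, \emph{Introduction to Piecewise-Linear Topology}, Springer, 1972.

\bibitem{Sm} J. R. Smith, \emph{Homology surgery theory and perfect groups}, Topology 16 (1977), 461--463.

\bibitem{Vo} P. Vogel, \emph{On the obstruction group in homology surgery}, Publ. Math. IH\'ES 55 (1982), 165--206.

\bibitem{Wa1} C. T. C. Wall, \emph{Classification problems in differential topology IV. Thickenings}, Topology 5 (1966), 73--94.

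\bibitem{Wa2} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971), 597--604.

\bibitem{Wa3} C. T. C. Wall, \emph{Surgery on Compact Manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem{Ze} E. C. Zeeman, \emph{Seminar on Combinatorial Topology}, IH\'ES, 1963.

\end{thebibliography}

\end{document}
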